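\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\id}{\operatorname{id}}

\newtheorem{tm}{Theorem}[section]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{prop}[tm]{Proposition}
\newtheorem{cy}[tm]{Corollary}
\theoremstyle{definition}
\newtheorem{ques}[tm]{Question}
\newtheorem{rem}[tm]{Remark}

\title{Geometric Boundedness and Supercritical Handles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Which open manifolds carry a geometrically bounded symplectic form? Gromov's $h$-principle gives no control at infinity, and Eliashberg's existence theorem for Stein structures in dimension $2n$ stops at handles of index $n$. We show that an almost complex manifold built from handles of index at most $2n-4$ carries a geometrically bounded symplectic form, in the given homotopy class and in any cohomology class. This follows from an existence $h$-principle for Liouville cobordisms in the same range. In particular, a compact almost complex manifold whose boundary inclusion is $3$-connected is a Liouville domain. The proof trades a handle of supercritical index for handles of lower index and one round handle, modeled on a Liouville domain of Massot, Niederkr\"uger and Wendl.
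\end{abstract}

\section{Introduction}

Let $M$ be an open manifold of dimension $2n$. By Gromov's $h$-principle \cite{Gromov}, every nondegenerate $2$-form on $M$ can be deformed to a symplectic form in any chosen cohomology class. Nothing is known about the resulting form at infinity, so holomorphic curves of bounded area may leave every compact set. One would like to know how much of this flexibility remains once completeness is demanded. Groman \cite{Groman} has found obstructions to completeness when either the symplectic form or the complex structure is held fixed. Here we allow both to move. We find that there is then no obstruction, provided $M$ needs no handles of index $2n-3$ or higher.

\subsection{The results}

Two nondegenerate $2$-forms are called \emph{homotopic} if they are joined by a path of nondegenerate $2$-forms. Homotopy classes of such forms correspond to homotopy classes of almost complex structures. We use the classical notion of completeness \cite{Sikorav}. A symplectic form $\omega$ is \emph{geometrically bounded} if, for some compatible $J$, the metric $g_J=\omega(\cdot,J\cdot)$ is complete, has bounded sectional curvature, and has injectivity radius bounded away from zero.

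\begin{ques}\label{ques:main}
Which nondegenerate $2$-forms on an open manifold are homotopic to geometrically bounded symplectic forms?
\end{ques}

Say that $M$ has \emph{index at most $k$} if it carries a proper Morse function, bounded from below, whose critical points have index at most $k$. Every open manifold has index at most $2n-1$. If the index is at most $n$ and $n\ge3$, the answer to Question~\ref{ques:main} is ``all of them'', by Eliashberg's existence theorem for Stein structures \cite{Eliashberg,EG}. We know of no general existence result for any larger index.

\begin{tm}\label{tm:1}
Let $M$ be a connected open manifold of dimension $2n\ge6$ and of index at most $2n-4$. Let $\eta$ be a nondegenerate $2$-form on $M$ and let $a\in H^2(M;\bR)$. Then $\eta$ is homotopic to a geometrically bounded symplectic form $\omega$ with $[\omega]=a$. If $a=0$, one can take $\omega=d\lambda$, where the Liouville vector field of $\lambda$ is complete and $M$ is exhausted by Liouville domains.
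\end{tm}

Theorem~\ref{tm:1} is a consequence of a statement about compact manifolds. A \emph{Liouville structure} on a compact cobordism $C$ from $\partial_-C$ to $\partial_+C$ is a $1$-form $\lambda$ such that $d\lambda$ is symplectic and the Liouville field $Z$, defined by $\iota_Zd\lambda=\lambda$, points inward along $\partial_-C$ and outward along $\partial_+C$. When $\partial_-C$ is empty, $(C,\lambda)$ is a \emph{Liouville domain}. We say that $C$ has index at most $k$ if it is built on $\partial_-C$ from handles of index at most $k$.

\begin{tm}\label{tm:2}
Let $C$ be a compact cobordism of dimension $2n\ge6$ and of index at most $2n-4$, with $\partial_-C$ possibly empty. Let $\eta$ be a nondegenerate $2$-form on $C$. Suppose that near $\partial_-C$ we have $\eta=d\lambda_0$, and that the Liouville field of $\lambda_0$ points inward. Then $C$ has a Liouville structure $\lambda$ such that $\lambda=\lambda_0$ near $\partial_-C$, and $d\lambda$ is homotopic to $\eta$ by a homotopy fixed near $\partial_-C$.
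\end{tm}

The theorem goes beyond Eliashberg's as soon as $2n\ge10$. For domains, its hypothesis has a homotopy-theoretic form.

\begin{cy}\label{cy:domain}
Let $W$ be a compact connected manifold of dimension $2n\ge8$ with nonempty boundary, such that $(W,\partial W)$ is $3$-connected. Then every almost complex structure on $W$ is homotopic to one compatible with a Liouville structure.
\end{cy}

By comparison, a Weinstein structure forces $(W,\partial W)$ to be $(n-1)$-connected. We record two more consequences. The first says that in our range the failure of geometric boundedness can always be repaired by a deformation.

\begin{cy}\label{cy:deform}
If $M$ is as in Theorem~\ref{tm:1}, every symplectic form on $M$ is joined to a geometrically bounded one by a path of cohomologous symplectic forms.
\end{cy}

\begin{cy}\label{cy:fill}
Let $N$ be a closed, $2$-connected, stably complex manifold of odd dimension at least $9$, with $\dim N\not\equiv1\pmod 8$. Then $N$ is the boundary of a Liouville domain. In particular, every homotopy sphere of such a dimension carries a Liouville fillable contact structure.
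\end{cy}

\begin{rem}
The Stein analogue of Corollary~\ref{cy:fill} is false, as shown by Bowden, Crowley and Stipsicz \cite{BCS}. For instance, a Stein filling of a homotopy $13$-sphere is a $6$-connected $14$-manifold, and so is parallelizable. The exotic $13$-spheres bound no parallelizable manifold \cite{KM}.
\end{rem}

\subsection{The round-handle mechanism}

Liouville domains with homology above the middle dimension were first found by McDuff \cite{McDuff}. Geiges \cite{Geiges} and Mitsumatsu \cite{Mitsumatsu} gave further examples in dimensions four and six. Massot, Niederkr\"uger and Wendl \cite{MNW} then produced, in each even dimension, a Liouville domain $Y\times[-1,1]$ with $Y$ a torus bundle over a torus. These manifolds are very special. Our aim is to extract from them a single handle of high index and to cancel the rest of their topology.

A Weinstein $1$-handle is the product of a ball with a square. Avdek \cite{Avdek} showed that the ball can be replaced by any Liouville domain $\Sigma$. If $\Sigma$ is a thickening of a closed connected manifold $Y$, the result is a Morse--Bott handle of index one with critical manifold $Y$. Borrowing Asimov's term \cite{Asimov}, we call it a \emph{round handle}. It amounts to a package of ordinary handles, exactly one of which has the top index $\dim Y+1$, and this index can exceed $n$. The proof has three parts.
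\begin{itemize}
\item \emph{Attaching.} If $\Sigma=V\times D^2$, the round handle can be attached along any formal attaching map. This follows from Gromov's $h$-principle for contact embeddings of codimension two.
\item \emph{Trading.} If the round handle embeds suitably in Euclidean space, an ordinary handle of index $k=\dim Y+1$ can be cut into one round handle and handles of index less than $k$. This allows an induction on $k$.
\item \emph{Embedding.} After passing to a finite cover, the torus bundles of \cite{MNW} embed in Euclidean space in codimension four, with the required framing. This is proved in Section~\ref{sec:blocks} by homotopy theory and surgery.
\end{itemize}

\subsubsection{A 10-dimensional example}
The first new case is a $6$-handle in dimension $10$. Here $Y$ is a $T^3$-bundle over $T^2$ coming from a totally real cubic field, and $\Sigma=Y\times[-1,1]\times D^2$. We obtain a Liouville structure on $S^6\times D^4$, built from Weinstein handles and one round handle. More generally, $X\times D^4$ is a Liouville domain for every closed stably complex manifold $X$ of even dimension.

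\subsection{Comparison with rigidity and flexibility results}

Groman \cite[Theorem~1.2]{Groman} shows that, under a rationality assumption, excising a symplectic hypersurface destroys geometric boundedness. He also shows that the complex structures on certain line bundles $\mathcal O(D)$ are not geometrically bounded for any compatible form \cite[Theorems~1.8 and~1.9]{Groman}. Both obstructions come from holomorphic curves of bounded area. Theorem~\ref{tm:1} shows that, in its range, no such argument can depend only on the homotopy class of the structure. For example, the curves used for $\mathcal O(D)$ are also present in $\mathcal O(D)\oplus\mathcal O$, whose total space satisfies the hypothesis of Theorem~\ref{tm:1} when the base is smooth. Similarly, the standard form on $\bC^n\setminus\bC^l$ deforms to a geometrically bounded one whenever $2\le l<n$, although this manifold has no Weinstein structure if $2l+1<n$.

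On the flexible side, Eliashberg and Murphy \cite{EMurphy} construct Liouville cobordisms with no restriction on the index. They need a nonempty overtwisted concave boundary, so their theorem produces no domains. Theorem~\ref{tm:2} allows any concave boundary, but unlike \cite{EMurphy} it gives no control over the contact structure on $\partial_+C$. The flexibility of stabilized domains $V\times D^2$ was used by Eliashberg, Ogawa and Yoshiyasu \cite{EOY}, who show that their completions are Weinstein when the topology permits. We use it in the range where the topology does not.

\subsection{The last three indices}

The number $4$ in our results is a sum: one dimension for the interval in $Y\times[-1,1]$, two for the disc needed in Gromov's theorem, and one for the cocore of the square. The method says nothing about the remaining indices.

\begin{ques}
Do Theorems~\ref{tm:1} and~\ref{tm:2} hold for indices $2n-3$, $2n-2$ and $2n-1$ when $n$ is large? In particular, does $S^{2n-1}\times\bR$ carry a geometrically bounded symplectic form?
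\end{ques}

\section{Proofs}\label{sec:proofs}

Corners are smoothed without comment. We call a pair $(C,\eta)$ \emph{realizable} if $\eta$ has the form required in Theorem~\ref{tm:2} near $\partial_-C$ and the conclusion of that theorem holds. Homotopies of nondegenerate forms extend from subcobordisms. So we may realize a composition of cobordisms one piece at a time, starting from the bottom.

\subsection{Three quoted theorems}

\begin{tm}[Eliashberg \cite{Eliashberg}; see {\cite[Theorem~13.1]{CE}}]\label{tm:eli}
The conclusion of Theorem~\ref{tm:2} holds for every cobordism of dimension $2n\ge6$ and index at most $n$.
\end{tm}

Contact structures are cooriented. A \emph{formal contact embedding} of $(N_0,\xi_0)$ in $(N,\xi)$ is an embedding $f$ together with a path $F_s\colon TN_0\to TN$, $s\in[0,1]$, of bundle monomorphisms covering $f$. We require that $F_0=df$, that $F_1^{-1}(\xi)=\xi_0$ as cooriented distributions, and that $F_1\colon\xi_0\to\xi$ be conformally symplectic. A contact embedding is a formal one with $F_s\equiv df$.

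\begin{tm}[Gromov \cite{Gromov}; see {\cite[Section~12.3]{EM}}]\label{tm:gromov}
Suppose $N_0$ has no compact component and $\dim N\ge\dim N_0+2$. Then every formal contact embedding of $N_0$ in $N$ is joined to a contact embedding by a path of formal contact embeddings.
\end{tm}

\begin{tm}[Wall \cite{Wall}]\label{tm:wall}
Let $C$ be a compact connected cobordism of dimension $d$. If $(C,\partial_+C)$ is $r$-connected and $r\le d-4$, then $C$ is built on $\partial_+C$ from handles of index greater than $r$. Equivalently, $C$ has index at most $d-r-1$.
\end{tm}

\subsection{Attaching round handles}

Let $(V,\beta)$ be a Liouville domain of dimension $2n-4$. The associated \emph{round handle} is
\[
R=V\times D^2\times[-1,1]_y\times[-1,1]_x,\qquad
\lambda_R=\beta+\tfrac12r^2d\vartheta+x\,dy+2y\,dx,
\]
where $(r,\vartheta)$ are polar coordinates on $D^2$. Its Liouville field is
\[
Z_\beta+\tfrac12r\partial_r+2y\partial_y-x\partial_x .
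\]
This field enters $R$ through $\partial_-R:=\{x=\pm1\}$ and exits through all other faces. The contact form induced on $\partial_-R$ is $\beta+\frac12r^2d\vartheta\pm dy$.

\begin{lm}\label{lem:round}
Let $C$ be obtained from $N\times[0,1]$ by attaching $R$ along an embedding $\varphi\colon\partial_-R\to N\times\{1\}$. Let $\eta$ be a nondegenerate form on $C$ which near $\partial_-C$ is as in Theorem~\ref{tm:2}. If $\eta|_R$ is homotopic to $d\lambda_R$, then $(C,\eta)$ is realizable.
\end{lm}

\begin{proof}
Step 1: \emph{The formal attaching map.}
After a homotopy fixed near $\partial_-C$, we have $\eta=d\lambda_R$ on $R$. Write $\lambda_0=e^t\alpha$ near $N\times\{0\}$, and match the collar direction with the Liouville field along $\partial_-R$.

A nondegenerate form on $TN\oplus\bR\partial_t$ is written $dt\wedge\alpha'+\sigma$ with $\alpha'\wedge\sigma^{n-1}\ne0$. That is, it is an almost contact structure $(\alpha',\sigma)$ on $N$. So $\eta$ defines, over the image of $\varphi$, a path of almost contact structures. It runs from the contact structure of $N$ to the one pushed forward from $\partial_-R$.

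The cobordism $C$ deformation retracts to the union of $\partial_-C$, $\varphi(\partial_-R)\times[0,1]$ and $R$. Therefore $\varphi$ and this path determine $(C,\eta)$ up to diffeomorphism and homotopy fixed near $\partial_-C$. By isotopy extension, deforming $\varphi$ and the path does not change the outcome.

The group $GL^+(2n-1,\bR)$ acts transitively on linear almost contact structures inducing a given orientation. So our path is induced by a formal contact embedding $(\varphi,F_s)$ of $\partial_-R$ in $N$. Conversely, a formal contact embedding determines such a path up to contractible choice. We may therefore replace $(\varphi,F_s)$ by any formal contact embedding in the same path component. We may also shrink the factor $D^2$.

\smallskip
Step 2: \emph{Making it contact.}
Write $\partial_-R=N_0\times D^2$, where $N_0=V\times[-1,1]\times\{\pm1\}$ has the contact form $\beta\pm dy$. Restrict $(\varphi,F_s)$ to $N_0\times\{0\}$, and enlarge $N_0$ slightly to an open manifold. This is a formal contact embedding of codimension two. By Theorem~\ref{tm:gromov} it is joined to a contact embedding $f$.

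The factor $D^2$ trivializes the normal bundle of each $F_s$, and for $s=1$ this is a trivialization of the conformal symplectic normal bundle. Carry these trivializations along the path, by homotopy lifting. We obtain a trivialization of the conformal symplectic normal bundle of $f$. The contact neighborhood theorem \cite[Theorem~2.5.15]{GeigesBook} extends $f$ to a contact embedding $\varphi'$ of $N_0\times D^2_\varepsilon$ inducing it. A thin tubular neighborhood is determined by its normal derivative up to contractible choice. Hence $\varphi'$ is in the path component of the restriction of $(\varphi,F_s)$. By Step~1, we may assume that $\varphi$ is a contact embedding and that $F_s\equiv d\varphi$.

\smallskip
Step 3: \emph{Gluing.}
This step is the construction of \cite{Avdek}. Choose a large constant $c$ and a positive function $h$ on $N$ such that $\varphi^*(e^h\alpha)=c\lambda_R|_{\partial_-R}$. Glue $(R,c\lambda_R)$ to the top of the region $\{0\le t\le h\}$ in the symplectization $(\bR\times N,e^t\alpha)$, matching the Liouville flows. The two primitives agree, so they define a $1$-form $\lambda$ on the union. The Liouville field is outward transverse to every face of the upper boundary, and it remains so when the corners are smoothed. Thus $\lambda$ is a Liouville structure on $C$ extending $\lambda_0$. The form $d\lambda$ is the one associated in Step~1 with the contact embedding $\varphi$, so it is homotopic to $\eta$ relative to a neighborhood of $\partial_-C$.
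\end{proof}

\subsection{Trading a handle}

The following proposition is proved in Section~\ref{sec:blocks}.

\begin{prop}\label{prop:blocks}
Let $n+1\le k\le2n-4$ and put $q=2n-k$. There exist a closed connected oriented manifold $Y$ of dimension $k-1$, a Liouville domain $V\cong Y\times D^{q-3}$, and an embedding
\[
e\colon\ Y\times D^q\cong V\times D^2\times[-1,1]_y\longrightarrow\bR^{2n-1}
\]
with the following property. The embedding $e\times\id\colon R\to\bR^{2n}$ pulls back the standard symplectic form to a form homotopic to $d\lambda_R$.
\end{prop}

\begin{lm}\label{lem:trade}
Let $n+1\le k\le2n-4$, and let $R$ be the round handle of Proposition~\ref{prop:blocks}. Let $C$ be a connected cobordism of dimension $2n$ with a single handle, of index $k$, and let $\eta$ be a nondegenerate $2$-form on $C$. Then $C=C_-\cup R\cup C_+$, where
\begin{enumerate}
\item[$(1)$] $C_-$ is a cobordism starting at $\partial_-C$, of index at most $k-2$;
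\item[$(2)$] $R$ is attached to $\partial_+C_-$ along $\partial_-R$, and $\eta|_R$ is homotopic to $d\lambda_R$;
\item[$(3)$] $C_+$ is a cobordism ending at $\partial_+C$, of index at most $k-1$.
\end{enumerate}
\end{lm}

\begin{proof}
Step 1: \emph{An auxiliary handlebody.}
Identify $Y\times D^q$ with its image under $e$, and enlarge it slightly to a tube $Y\times D^q_+$. Choose disjoint embedded loops $\gamma_1,\dots,\gamma_p\subset Y$ generating $H_1(Y;\bZ)$, and a point $v\in\partial D^q_+$. Since $q\ge4$, general position shows that the loops $\gamma_j\times\{v\}$ bound disjoint embedded $2$-discs in the exterior of $Y\times D^q_+$.

The directions tangent to $\partial D^q_+$ give a normal $(q-1)$-frame along the boundary of each disc. It extends over the disc, because the Stiefel manifold of $(q-1)$-frames in $\bR^{2n-3}$ is simply connected. Add the resulting $2$-handle to $\gamma_j\times D^q_+$. We obtain disjoint $(q+1)$-discs $E_j\subset\bR^{2n-1}$. The disc $E_j$ meets $Y$ transversely in $\gamma_j$, and its boundary misses $Y\times D^q$.

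Let $\mathcal B\subset\bR^{2n-1}$ be a ball containing all of this. In $\mathcal B\times[1,2]$, push the interior of each $E_j\times\{1\}$ slightly inside, and remove a thin tubular neighborhood of the pushed disc. Call the result $P$. Removing a boundary-parallel $(q+1)$-disc from a $2n$-ball amounts to attaching a handle of index $2n-q-2=k-2$, whose cocore is the trace of the push. So $P$ is a ball with $p$ handles of index $k-2$. In particular, $P$ is simply connected.

The boundary of $P$ contains $Y\times D^q\times\{1\}$. The class dual to the $j$th cocore restricts on $Y$ to the Poincar\'e dual of $E_j\cap Y=\gamma_j$. Hence $H^{k-2}(P)\to H^{k-2}(Y)$ is onto. Since $H^i(P)=0$ for $i\ge k-1$, the sequence of the pair gives
\begin{equation}\label{eq:PY}
H^{k-1}(P,Y)=0,\qquad H^k(P,Y)\cong H^{k-1}(Y)\cong\bZ,\qquad H^i(P,Y)=0\quad\text{for }i>k.
\end{equation}

\smallskip
Step 2: \emph{Placing the round handle.}
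Write $C=(N\times[-1,3])\cup H$, where the $k$-handle $H$ is attached to $N\times\{3\}$. Embed $\mathcal B$ in $N$ away from the attaching region, so that $\eta$ induces the standard orientation on $\mathcal B\times[-1,3]$. On this contractible set, $\eta$ is homotopic to the standard form. Put
\[
C_-=(N\times[-1,0])\sqcup P,\qquad R_0=Y\times D^q\times[0,1].
\]
Then (1) holds. By Proposition~\ref{prop:blocks}, $\eta|_{R_0}$ is homotopic to $d\lambda_R$, after rescaling the last coordinate.

We now make the round handle run once over $H$. Extend the core of $H$ vertically to a $k$-disc $D$ with boundary in $N\times\{0\}$. Choose an arc in $N\times\{0\}$ from $Y$ to $\partial D$. Along it, form the boundary connected sum of $Y\times[0,1]$ and $D$, using a thin band lying just above $N\times\{0\}$. The result is again diffeomorphic to $Y\times[0,1]$. The normal framing extends over the band and the disc, and we let $R$ be the corresponding thin tubular neighborhood.

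Shrinking the disc and the band is an isotopy from $R$ to $R_0$ in $C$. It moves the attaching region, but this is irrelevant for the homotopy class of $\eta|_R$. So (2) holds. Put $K=C_-\cup R$, and let $C_+$ be the closure of $C\setminus K$.

\smallskip
Step 3: \emph{Cohomology.}
Let $\pi=\pi_1(C)$, and take coefficients in the local system $\bZ\pi$. This system is trivial on the simply connected set $R\cup P$, and its stalk is free abelian. By excision,
\[
H^*(K,\partial_-C)\cong H^*(P,Y;\bZ)\otimes\bZ\pi .
\]
The group $H^*(C,\partial_-C)$ is $\bZ\pi$, concentrated in degree $k$ and generated by the class dual to the cocore of $H$. This cocore misses $C_-$ and meets the core $Y\times[0,1]$ of $R$ transversely in one point. So by \eqref{eq:PY}, the restriction $H^k(C,\partial_-C)\to H^k(K,\partial_-C)$ is an isomorphism. Also by \eqref{eq:PY}, $H^i(K,\partial_-C)=0$ for $i=k-1$ and for $i>k$. The sequence of the triple $(C,K,\partial_-C)$ now gives
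\begin{equation}\label{eq:vanish}
H^i(C,K)=0\qquad\text{for all }i\ge k.
\end{equation}

\smallskip
Step 4: \emph{The index of $C_+$.}
A handle decomposition of $Y$ divides $R$ into ordinary handles of index at most $k$. So both $K$ and $C$ have index at most $k$. Turning the handles upside down, $C$ is obtained from $C_+$, and also from $\partial_+C$, by attaching handles of index at least $q\ge4$. Hence $C_+$ and $\partial_+C$ are connected, and both inclusions into $C$ are isomorphisms on $\pi_1$. By Poincar\'e--Lefschetz duality, excision and \eqref{eq:vanish},
\[
H_i(C_+,\partial_+C)\cong H^{2n-i}(C,K)=0\qquad\text{for }i\le q.
\]
The relative Hurewicz theorem in the universal cover shows that $(C_+,\partial_+C)$ is $q$-connected. Since $q\le2n-4$, Theorem~\ref{tm:wall} shows that $C_+$ has index at most $2n-q-1=k-1$.
\end{proof}

\subsection{Proof of Theorem~\ref{tm:2}}

\begin{proof}
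We show by induction on $k$ that the conclusion holds for cobordisms of index at most $k$. For $k\le n$ this is Theorem~\ref{tm:eli}. Let $n+1\le k\le2n-4$. Working one handle at a time, we may assume that $C$ is connected and has a single handle, of index $k$. Decompose it as in Lemma~\ref{lem:trade}.

The inductive hypothesis realizes $C_-$. Extending the homotopy over $C$ does not change the homotopy class of $\eta|_R$. So Lemma~\ref{lem:round} extends the Liouville structure over $R$. The inductive hypothesis then extends it over $C_+$.
\end{proof}

\subsection{Proof of Theorem~\ref{tm:1}}

\begin{proof}
Regular sublevel sets of the Morse function give an exhaustion $W_1\subset W_2\subset\cdots$ of $M$. Put $N_i=\partial W_i$ and $C_i=W_i\setminus\operatorname{Int}W_{i-1}$, with $W_0=\varnothing$. Apply Theorem~\ref{tm:2} to $C_1,C_2,\dots$ in turn. The $i$th homotopy is fixed on $W_{i-1}$, so the homotopies can be concatenated. We obtain a form $\lambda$ on $M$ such that $d\lambda$ is homotopic to $\eta$ and each $W_i$ is a Liouville domain.

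Choose disjoint two-sided collars of the $N_i$ on which $\lambda=e^t\alpha_i$. Choose a $d\lambda$-compatible almost complex structure $J_0$ which is $t$-invariant on the collars. Choose a closed form $\kappa$ representing $a$ which, on each collar, is pulled back from $N_i$. Take $\kappa=0$ if $a=0$. Extend these data to
\[
\widehat C_i=C_i\cup\big([0,\infty)\times N_i\big)
\]
by the same formulas. On the added end, the metric $g_i=d\lambda(\cdot,J_0\cdot)$ is $e^t$ times a translation-invariant metric.

Fix a small $\delta>0$. For all sufficiently large constants $s_i$, the metric $s_ig_i$ has the following properties on $\widehat C_i$. Its curvature is at most $1$ in absolute value. Its injectivity radius is at least $1$, where near $\partial_-C_i$ we include the adjacent half-collar. The tensors $\nabla J_0$, $\nabla^2J_0$, $\kappa$, $\nabla\kappa$ and $\nabla^2\kappa$ have norm at most $\delta$. Finally, the half-collars have width at least $2$. Choose such constants with $T_i:=\log(s_{i+1}/s_i)\ge1$.

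Insert the cylinder $[0,T_i]\times N_i$ between $C_i$ and $C_{i+1}$. Set $\lambda'=s_i\lambda$ on $C_i$ and $\lambda'=s_ie^t\alpha_i$ on the cylinder. The new manifold is diffeomorphic to $M$, with $d\lambda'$ homotopic to $d\lambda$ and $[\kappa]=a$. The metric $g=d\lambda'(\cdot,J_0\cdot)$ is complete, since a divergent path crosses infinitely many collars. It satisfies all the bounds above. The Liouville field is complete backward because it points out of each $W_i$. It is complete forward because $\sum T_i=\infty$. This proves the case $a=0$.

In general put $\omega=d\lambda'+\kappa$. For small $\delta$, all the forms $d\lambda'+\tau\kappa$ with $\tau\in[0,1]$ are symplectic. Let $J$ be obtained from $\omega$ and $g$ by polar decomposition. Then $g_J$ is uniformly equivalent to $g$, and its first two covariant derivatives with respect to $g$ are bounded. So $g_J$ is complete, has bounded curvature, and its unit balls have volume bounded from below. By \cite{CGT}, its injectivity radius is bounded away from zero.
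\end{proof}

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cy:domain}]
By Theorem~\ref{tm:wall} with $r=3$, the manifold $W$ has index at most $2n-4$. Apply Theorem~\ref{tm:2} with $\partial_-C=\varnothing$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cy:deform}]
Apply Theorem~\ref{tm:1} to the given form and its cohomology class. On an open manifold, cohomologous symplectic forms which are homotopic are joined by a path of cohomologous symplectic forms \cite[Section~10.2]{EM}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cy:fill}]
Since $H^2(N)=0$, the stable complex structure lifts to an $SU$-structure. The $SU$-bordism groups vanish in odd dimensions not congruent to $1$ modulo $8$ \cite{CF}. So $N$ bounds an $SU$-manifold $W$ of dimension $2n\ge10$. Since $BSU$ is $3$-connected, surgery in the interior makes $W$ $3$-connected. Then $(W,N)$ is $3$-connected, and $W$ has index at most $2n-4$. In particular, its stable complex structure comes from an almost complex structure. Apply Corollary~\ref{cy:domain}. For the last assertion, recall that homotopy spheres are stably parallelizable \cite{KM}.
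\end{proof}

\section{The building blocks}\label{sec:blocks}

\subsection{Liouville domains from number fields}\label{subsec:fields}

We recall the examples of \cite{MNW} in convenient coordinates. Let $m\ge3$, and choose a totally real number field of degree $m$. Its real embeddings $u\mapsto(u_1,\dots,u_m)$ identify its ring of integers with a lattice $\Lambda\subset\bR^m$. Put $T=\bR^m/\Lambda$. Let $\Gamma\cong\bZ^{m-1}$ be a subgroup of finite index in the group of totally positive units. It acts on $T^*T$ by
\[
\theta_i\mapsto u_i\theta_i,\qquad p_i\mapsto u_i^{-1}p_i,
\]
preserving $\beta=\sum p_i\,d\theta_i$. Since $u_1\cdots u_m=1$, it also preserves $s=p_1\cdots p_m$. Define
\[
V_\Gamma=\{p_2,\dots,p_m>0,\ |s|\le1\}/\Gamma,\qquad Y_\Gamma=\{s=0\}\subset V_\Gamma .
\]
By Dirichlet's unit theorem, $\Gamma$ acts on the coordinates $t_i=\log p_i$, $i\ge2$, as a lattice of translations. So $Y_\Gamma$ is a $T$-bundle over the torus $B=\bR^{m-1}/\Gamma$. It has dimension $d=2m-1$, and $V_\Gamma\cong Y_\Gamma\times[-1,1]_s$. The Liouville field $Z=\sum p_i\partial_{p_i}$ satisfies $Zs=ms$, so $(V_\Gamma,\beta)$ is a Liouville domain.

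Put $w_1=(p_2\cdots p_m)^{-1}$ and $w_i=p_i$ for $i\ge2$. The vector fields $w_i\partial_{p_i}$ and $w_i^{-1}\partial_{\theta_i}$ are $\Gamma$-invariant and form a symplectic frame. Along $Y_\Gamma$, this frame consists of $\partial_s$ and
\begin{equation}\label{eq:frame}
\partial_{t_2},\dots,\partial_{t_m},\quad w_1^{-1}\partial_{\theta_1},\dots,w_m^{-1}\partial_{\theta_m}.
\end{equation}
We regard $Y_\Gamma$ as framed by \eqref{eq:frame}.

\begin{rem}
The completion of $V_\Gamma$ is geometrically bounded, and hence so is its cover $U\times T$, where $U=\{p_2,\dots,p_m>0\}$. The set $U$ is convex and is not the whole space. So \cite[Theorem~1.3]{Groman} needs the hypothesis, used in its proof, that some nonzero integral linear function is bounded below on $U$. Here no such function exists.
\end{rem}

\subsection{Desuspending the fundamental class}

Let $Y$ be a closed framed $d$-manifold. Call an embedding $Y\times D^c\to\bR^{d+c}$ \emph{framed} if its differential takes the product frame to a frame homotopic to a constant one. Framed embeddings exist for large $c$. Their collapse maps $S^{d+c}\to\Sigma^cY_+$ represent the class $[Y]\in\pi_d^s(Y_+)$, which is the framed bordism class of the identity map.

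A circle has a framed embedding $S^1\times D^2\to\bR^3$: twist the standard normal frame once. By iteration, a torus with a translation-invariant frame has a framed embedding with $c=2$.

The next lemma kills an obstruction by passing to a finite cover, in the spirit of Deligne and Sullivan \cite{DS}.

\begin{lm}\label{lem:desuspend}
After $\Gamma$ is replaced by a subgroup of finite index, the class $[Y_\Gamma]$ is represented by a map $S^{d+3}\to\Sigma^3(Y_\Gamma)_+$.
\end{lm}

\begin{proof}
Step 1: \emph{A fiberwise collapse map.}
Let $Q_c$ be the space of pointed maps $S^c\wedge S^m\to S^c\wedge T_+$. We stabilize by adding coordinates at the end of $S^c$, and write $Q_\infty$ for the limit. The group $\Gamma$ acts on $T_+$ and hence on $Q_c$. We underline a $\Gamma$-space to denote the associated bundle over $B$.

For large $L$, choose a fiberwise embedding $Y_\Gamma\times D^L\to B\times\bR^{m+L}$ which is framed with respect to the vertical part of \eqref{eq:frame}. Collapsing gives a section $\sigma$ of $\underline Q_L$. Over a base point $b_0\in B$, we may take the embedding to be the stabilization of a framed embedding of $T\times D^2$. Then $\sigma(b_0)\in Q_2$.

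Now smash $\sigma$ on the left with the identity of $S^1$, keeping its name. It is still the collapse map of a fiberwise framed embedding. We have $\sigma(b_0)\in Q_3$, and $\sigma$ is the identity on the first sphere coordinate. We will deform $\sigma$ into $\underline Q_3$ over a finite cover of $B$.

\smallskip
Step 2: \emph{The obstruction.}
Let $F$ be the homotopy fiber of $\Omega^3\Sigma^3T_+\to\Omega^\infty\Sigma^\infty T_+$, and put $G=\Omega^{m-1}F$. There is a $\Gamma$-equivariant fiber sequence
\[
Q_3\to Q_\infty\to G.
\]
Since $m\ge3$, it is a sequence of double loop spaces and double loop maps. Consider pairs consisting of a section of $\underline Q_\infty$ and a homotopy lift to $Q_3$ of its value at $b_0$. Let $\mathcal A$ be the abelian group of homotopy classes of such pairs. Let $\mathcal H$ be the abelian group of homotopy classes of sections of $\underline G$ which are trivial at $b_0$. The fiber sequence gives a homomorphism $\partial\colon\mathcal A\to\mathcal H$, whose kernel consists of the classes coming from sections of $\underline Q_3$. Put $z=\partial[\sigma]$. Its construction commutes with passing to covers of $B$.

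\smallskip
Step 3: \emph{The obstruction is torsion.}
Let $\psi$ be postcomposition with a map of degree two on the first sphere coordinate of the target. It commutes with $\Gamma$ and with stabilization. So it acts on the fiber sequence, and additively on $\mathcal A$ and $\mathcal H$, commuting with $\partial$. Because $\sigma$ is the identity on the first coordinate, $\psi\sigma$ is also obtained by \emph{precomposing} $\sigma$ with the map of degree two. Hence $\psi[\sigma]=2[\sigma]$, and so $\psi z=2z$.

The space $\Sigma^3T_+$ is a simply connected finite complex, so the groups $\pi_rG$ are finitely generated. It is also rationally a wedge of spheres. Its rational homotopy is therefore a free Lie algebra under the Whitehead product. The Hurewicz map is onto its reduced rational homology, with kernel spanned by the products of length at least two. Rational stable homotopy is rational homology, so $\pi_*G\otimes\bQ$ is identified with part of this kernel, up to a shift in degree.

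The map $\psi$ acts by $2$ on homology. Hence it acts by $2^l$ on products of length $l$, modulo longer products. Thus $\psi-2$ is invertible on each $\pi_rG\otimes\bQ$.

The skeleta of $B$ give a finite $\psi$-invariant filtration of $\mathcal H$. Its graded pieces are subquotients of the groups $H^r(B,b_0;\pi_rG)$, with local coefficients. It follows that $\psi-2$ is invertible on $\mathcal H\otimes\bQ$. So $\nu z=0$ for some integer $\nu>0$.

\smallskip
Step 4: \emph{Passing to a cover.}
Let $G_\nu$ be the homotopy fiber of the $\nu$th power map of $G$. It is a loop space with finite homotopy groups. Since $\nu z=0$, the class $z$ comes from a section $\tilde z$ of $\underline G_\nu$ which is trivial at $b_0$. The successive obstructions to contracting $\tilde z$ relative to $b_0$ lie in
\[
H^r(B,b_0;\pi_rG_\nu),\qquad 1\le r\le m-1.
\]
Any such class dies on a finite cover. Indeed, first pass to a cover on which the finite local system is constant, with stalk $A$. The group is then $\operatorname{Hom}(\bigwedge^r\Gamma,A)$, and it restricts to zero on the subgroup $|A|\cdot\Gamma$. After at most $m-1$ repetitions, $\tilde z$ is null-homotopic, and so $z=0$.

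\smallskip
Step 5: \emph{Conclusion.}
For the new $\Gamma$, the section $\sigma$ is homotopic to a section of $\underline Q_3$. This section gives a map $B_+\wedge S^{m+3}\to\Sigma^3(Y_\Gamma)_+$. Precompose it with a suspension of the collapse map $S^{m+1}\to B_+\wedge S^2$ of a framed embedding of $B\times D^2$. We obtain a map $S^{d+3}\to\Sigma^3(Y_\Gamma)_+$. Stably, it is the collapse map of the composite of the fiberwise embedding of $Y_\Gamma$ with the embedding of $B$. That composite is framed, so the map represents $[Y_\Gamma]$.
\end{proof}

\subsection{Embedding by surgery}

The following argument is a version of Browder's \cite{BrowderICM}. We include it because $Y$ is not simply connected and we need to control the framing.

\begin{lm}\label{lem:surgery}
Let $Y$ be a closed connected framed manifold of odd dimension $d$. If $[Y]$ is represented by a map $f\colon S^{d+3}\to\Sigma^3Y_+$, then there is a framed embedding $Y\times D^4\to\bR^{d+4}$.
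\end{lm}

\begin{proof}
Put $E=\Sigma^3Y_+\cup_fD^{d+4}$. Let
\[
g\colon\ Y\times S^3\to(Y\times S^3)/(Y\times\mathrm{pt})=\Sigma^3Y_+\subset E
\]
be the quotient map. The space $E$ is simply connected. Since $f$ has degree one, $H_i(E)=H_{i-3}(Y)$ for $0<i<d+3$, and $H_i(E)=0$ for $i\ge d+3$. By the van Kampen and Mayer--Vietoris theorems,
\[
S=(Y\times D^4)\cup_gE
\]
is simply connected and has the homology of $S^{d+4}$. Both $S$ and $(Y\times D^4,Y\times S^3)$ satisfy Poincar\'e duality with integer coefficients. By the five lemma, so does $(E,Y\times S^3)$, where $E$ is replaced by the mapping cylinder of $g$.

Frame $Y\times S^3$ as the boundary of $Y\times D^4$, and consider the class of $g$ in
\[
\Omega^{\mathrm{fr}}_{d+3}(E)=\Omega^{\mathrm{fr}}_{d+3}\oplus\pi^s_{d+3}(E).
\]
The first component vanishes because $Y\times S^3$ bounds. The second is the image of $\Sigma^3[Y]=[f]$, which vanishes in $E$. So $Y\times S^3$ bounds a stably framed manifold $X$ over which $g$ extends. The extension is a normal map of degree one to $(E,Y\times S^3)$, and it is the identity on the boundary.

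A normal map of degree one to a simply connected Poincar\'e pair of odd dimension at least five, which is a homology isomorphism on the boundary, is normally cobordant relative to the boundary to a homotopy equivalence \cite[Theorem~II.1.2]{Browder}. We may thus assume that $X\to E$ is a homotopy equivalence. Then $(Y\times D^4)\cup X$ is a homotopy sphere of dimension at least five, with a stable framing extending that of $Y\times D^4$.

Removing a point from the interior of $X$ leaves a manifold diffeomorphic to $\bR^{d+4}$. Any stable framing of $\bR^{d+4}$ is homotopic to a constant one. So we have embedded $Y\times D^4$ in such a way that the map $Y\to GL(d+4,\bR)$ given by the differential is stably null-homotopic. Since $\dim Y\le(d+4)-2$, it is null-homotopic.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:blocks}}

\begin{proof}
We have $4\le q\le n-1$. Put $l=q-4\ge0$ and $m=n+2-q\ge3$. By Lemmas~\ref{lem:desuspend} and~\ref{lem:surgery}, we can choose $\Gamma$ so that there is a framed embedding
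\[
e_0\colon\ V_\Gamma\times D^2\times[-1,1]_y\cong Y_\Gamma\times D^4\longrightarrow\bR^{2m+3}.
\]
As noted in Section~\ref{subsec:fields}, the frame \eqref{eq:frame} together with $\partial_s$ is a symplectic frame of $V_\Gamma$ along $Y_\Gamma$. Hence $e_0\times\id$ takes a symplectic frame of $R(V_\Gamma)$, the round handle associated with $V_\Gamma$, to a frame homotopic to a constant one. Composing $e_0$ with a reflection if necessary, it pulls back the standard form to a form homotopic to $d\lambda_{R(V_\Gamma)}$.

Let $D^*S^1$ be the unit cotangent bundle of the circle. It is a Liouville annulus, and it has an orientation-preserving embedding in $\bC$. Put
\[
V=V_\Gamma\times(D^*S^1)^l,\qquad Y=Y_\Gamma\times T^l.
\]
Then $\dim V=2m+2l=2n-4$ and $\dim Y=2m-1+l=k-1$. Moreover, $V\cong Y\times D^{l+1}=Y\times D^{q-3}$. Let $e$ be the product of $e_0$ with $l$ copies of the embedding of the annulus, with the factors suitably reordered. Its target is $\bR^{2m+3}\times\bC^l=\bR^{2n-1}$. An orientation-preserving embedding of surfaces preserves the homotopy class of the area form, so $e$ has the required property.
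\end{proof}

\end{document}
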